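\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bq}{\mathbf q}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bnu}{\boldsymbol\nu}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Sums of four squares: a pointwise ergodic theorem}
\author{Claude}
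\date{Autonomous unpublished manuscript}

\subjclass[2020]{37A44, 37A30, 11E25, 42B25, 11B30}
\keywords{Sums of four squares, discrete spherical averages, pointwise ergodic theorems, pinned distances, Gowers norms}

\begin{abstract}
We prove that, for a totally ergodic action of $\ZZ^4$, the averages of a bounded function over the representations of $N$ as a sum of four squares converge almost everywhere to its integral, as $N\to\infty$ through all integers not divisible by $4$. Magyar proved such a theorem for five or more squares in 2002, and it is false for three squares. As an application, we extend the pinned distance theorem of Lyall and Magyar to $\ZZ^4$. The proof cuts the spheres into circles and uses factorization in the Gaussian integers.
\end{abstract}

\maketitle

\section{Introduction}
Let $T=(T^y)_{y\in\ZZ^d}$ be a measure-preserving action of $\ZZ^d$ on a probability space $(X,\mu)$. Let $S_N=\{y\in\ZZ^d:|y|^2=N\}$ be the set of representations of $N$ as a sum of $d$ squares. When this set is non-empty, it defines the spherical average
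\begin{equation}
A_Nf(x)=\frac1{|S_N|}\sum_{y\in S_N}f(T^yx).
\end{equation}
The action is called \emph{totally ergodic} if $q\ZZ^d$ acts ergodically for every $q\geq1$. For $d\geq5$, Magyar, Stein and Wainger \cite{MSW} proved the maximal inequality for these averages in the range $p>d/(d-2)$. In the same dimensions, Magyar \cite{Mag02} proved that $A_Nf\to\int f\,d\mu$ almost everywhere whenever $T$ is totally ergodic and $f\in L^2(X)$. Both proofs use the circle method. On a dyadic range of $N$, the maximal function of its error term has $L^2$ norm $O(N^{1-d/4})$, so nothing is saved when $d=4$.

From now on $d=4$, unless otherwise stated. The sphere $S_{4^k}$ has only $24$ points, so the radii must be restricted. We put
$$
\cN=\{N\geq1:4\nmid N\}.
$$
By Jacobi's formula, $|S_N|=8\sum_{n|N}n$ for $N\in\cN$. Kloosterman's refinement of the circle method treats a single radius with an error $O(N^{-1/4+\epsilon})$ in $L^2$ \cite{Mag07}. This led to maximal inequalities along certain sparse sequences by Hughes \cite{Hug19}, and along lacunary subsequences of $\cN$ by Anderson and Madrid \cite{AM}. The squares of these errors are far from summable over $\cN$, and we know of no almost everywhere result along the full sequence.

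Our main theorem gives such a result. We write $e(t)=e^{2\pi it}$ and define the spectral measure $\nu_f$ on $\TT^4=\RR^4/\ZZ^4$ by $\int f(T^yx)\overline{f(x)}\,d\mu=\int e(y\cdot\xi)\,d\nu_f(\xi)$.

\begin{theorem}\label{th:main}
There are absolute constants $p_0<\infty$ and $C$ such that, for every measure-preserving action of $\ZZ^4$ and every $f\in L^{p_0}(X)$,
\begin{equation}\label{eq:main}
\int_X\limsup_{N\in\cN,\;N\to\infty}|A_Nf|^2\,d\mu\leq C\sum_{\theta\in\QQ^4/\ZZ^4}\frac{\nu_f(\{\theta\})}{\ord(\theta)^{1/2}},
\end{equation}
where $\ord(\theta)$ is the order of $\theta$ in $\TT^4$.
\end{theorem}

If $T$ is totally ergodic, the spectral measure of $f-\int f\,d\mu$ has no rational atoms. We thus obtain Magyar's theorem for four squares.

\begin{corollary}\label{cor:ergodic}
Let $T$ be totally ergodic and $f\in L^{p_0}(X)$. Then $A_Nf\to\int f\,d\mu$ almost everywhere as $N\to\infty$ in $\cN$.
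\end{corollary}

Ergodicity alone is not enough: if $f(T^yx)=(-1)^{y_1+\dots+y_4}f(x)$, then $A_Nf=(-1)^Nf$. Our exponent $p_0$ is large, and we do not reach $L^2$. Nor do we prove Hughes's conjecture that $\sup_{N\in\cN}|A_N|$ is bounded on $\ell^p(\ZZ^4)$ for $p>2$ (see \cite{Hug19}, and \cite{HNW} for its recent status). That is a different problem. A maximal inequality reduces convergence to a dense class of functions, but the usual class of coboundaries is of no help here, because $S_N$ is almost disjoint from its translates. Corollary \ref{cor:ergodic} supplies a dense class, so it extends to every $L^p$ on which a maximal inequality holds.

Lyall and Magyar \cite[Theorem 2]{LM} proved a pinned distance theorem with optimal density for subsets of $\ZZ^d$ with $d\geq5$. Theorem \ref{th:main} yields the four-dimensional case.

\begin{corollary}\label{cor:pinned}
Let $E\subset\ZZ^4$ have upper Banach density $\delta$, and let $0<\epsilon<\delta$. There are a positive integer $q$, bounded in terms of $\epsilon$, and a number $N_0$ with the following property. For every $N_1$ there is a point $x\in E$ such that
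$$
|E\cap(x+qS_N)|>(\delta-\epsilon)|S_N|\qquad\text{for all }N\in\cN\cap[N_0,N_1].
$$
\end{corollary}

The dimension in Corollary \ref{cor:ergodic} cannot be lowered to three, even if one keeps to $N\equiv1\pmod4$.

\begin{proposition}\label{prop:three}
For every free measure-preserving action of $\ZZ^3$ on a standard probability space, there are sets $B$ of arbitrarily small measure such that $\limsup_{N\equiv1\,(4)}A_N1_B=1$ almost everywhere.
\end{proposition}

Theorem \ref{th:main} rests on a minor arc estimate which is uniform in the radius. Given an action of $\ZZ^2$, we call $f$ \emph{$(Q,\eta)$-minor} if its spectral measure on $\TT^2$ vanishes within distance $\eta$, in the supremum norm, of all points of order at most $Q$. Throughout, $R$ is a large power of $2$, and
$$
L=\log R,\qquad \rho=R^{-99/100},\qquad \cN_R=\cN\cap(R^2/4,R^2].
$$

\begin{theorem}\label{th:minor}
There are absolute constants $p_0\geq400$, $C_1$ and $C$ with the following property. Let $f$ be real-valued with $\|f\|_{p_0}\leq1$. Suppose that $f$ is $(L^{C_1},\rho/4)$-minor for the action of $\ZZ^2\times\{0\}$ or of $\{0\}\times\ZZ^2$. Then
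$$
\sup_{N\in\cN_R}|A_Nf|\leq CL^{-1/14}+H
$$
for some function $H$ with $\|H\|_2\leq CL^{-1}$.
\end{theorem}

To prove it, we split the representations of $N$ by two linear conditions, so that $S_N$ becomes a union of circles in $\ZZ[i]$. Conjugating prime factors divides each circle into orbits, whose typical size is a power of $L$. These orbits also account for the angular equidistribution of lattice points on circles (see \cite{EH}). We show that $f$ has nearly square-root cancellation on all orbits apart from a proportion $L^{-A}$, where $A$ is as large as we please. The exceptional orbits are then so rare that a crude $L^2$ bound handles them for all radii at once.

The cancellation comes from a high moment, which we evaluate by the next theorem. Let $\BB(U)=\{z\in\ZZ[i]:|\re z|,|\im z|\leq U\}$, and let $\EE$ denote an average. A \emph{conjugate monomial} in $a=(a_1,\dots,a_t)$ is a formal product $b_1\cdots b_t$ with $b_l\in\{a_l,\bar a_l\}$.

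\begin{theorem}\label{th:multilinear}
Let $v_1,\dots,v_s$ be distinct conjugate monomials in $t$ variables, where $s\geq2$. There are $c>0$ and $p<\infty$, depending only on $t$, with the following property. Let $U,P_1,\dots,P_t$ be positive integers and $P=P_1\cdots P_t$. Suppose that $U\geq P^4$ and $2\leq Q\leq\min_lP_l^c$. For any measure-preserving action $T$ of $\ZZ[i]=\ZZ^2$, if $\|f_j\|_p\leq1$ for all $j$ and $f_1$ is $(Q,Q^2/(UP))$-minor, then
\begin{equation}\label{eq:multilinear}
\EE_{a\in\prod_l\BB(P_l)}\Big|\EE_{u\in\BB(U)}\int_X\prod_{j=1}^sf_j\big(T^{uv_j(a)}x\big)\,d\mu\Big|\ll_tQ^{-c}.
\end{equation}
\end{theorem}

Its proof uses two known techniques. The first is the concatenation of Tao and Ziegler \cite{TZ}, in the quantitative form of Kravitz, Kuca and Leng \cite{KKL}. The second is the degree lowering of Peluse \cite{Pel} and Peluse and Prendiville \cite{PP}. Krause, Mirek and Tao \cite{KMT} combined estimates of this kind with the multiplier theorem of Ionescu and Wainger \cite{IW} to study bilinear polynomial averages, and we use the same combination. Our treatment of the major arcs follows \cite{MSW,Mag02}, with the extra input of orthogonality between different denominators.

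Section \ref{sec:box} contains the facts on box norms that we need. Theorems \ref{th:multilinear} and \ref{th:minor} are proved in Section \ref{sec:minor}. In Section \ref{sec:main} we deduce Theorem \ref{th:main} and Corollary \ref{cor:pinned}, and prove Proposition \ref{prop:three}. The letters $C$ and $c$ stand for large and small positive constants which may change from line to line.

\section{Box norms on finite abelian groups}\label{sec:box}
Let $G$ be a finite abelian group. A function is \emph{$1$-bounded} if its modulus is at most $1$. We write $\hat f(\chi)=\EE_xf(x)\bar\chi(x)$ and $\Delta_hf(x)=f(x+h)\overline{f(x)}$. For a tuple $h=(h_1,\dots,h_r)$, we put $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_r}$. For a probability measure $\lambda$ on $G$, let $\tilde\lambda$ be the law of the difference of two independent samples. Given a tuple $\bmu=(\mu_1,\dots,\mu_r)$ of probability measures, define
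$$
[f]_{\bmu}=\EE_{x\in G}\,\EE_{h_1\sim\tilde\mu_1,\dots,h_r\sim\tilde\mu_r}\Delta_hf(x).
$$
This is non-negative if $r\geq1$. When all $\mu_j$ are uniform, it equals $\|f\|_{U^r}^{2^r}$, a power of the Gowers norm.

Let $h_1,\dots,h_r$ be independent random variables and let $h'$ be an independent copy of $h$. For $\varepsilon\in\{0,1\}^r$, let $h^\varepsilon$ be obtained from $h$ by changing $h_j$ to $h_j'$ whenever $\varepsilon_j=1$. Write $\cC$ for complex conjugation. If each $b_j$ is $1$-bounded and does not depend on $h_j$, then $r$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\Big|\EE_hF(h)\prod_{j=1}^rb_j(h)\Big|^{2^r}\leq\EE_{h,h'}\prod_\varepsilon\cC^{|\varepsilon|}F(h^\varepsilon).
\end{equation}
We use \eqref{eq:box} together with H\"older's inequality in any further parameters. For example, for $1$-bounded functions $f_\varepsilon$ and $r\geq1$,
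\begin{equation}\label{eq:GCS}
\Big|\EE_x\EE_{h_j\sim\tilde\mu_j}\prod_\varepsilon f_\varepsilon(x+\varepsilon\cdot h)\Big|^{2^r}\leq[f_0]_{\bmu}.
\end{equation}
To see this, write $h_j=k_j'-k_j$, shift $x$ by $\sum k_j$, and apply \eqref{eq:box} in the variables $k_j$.

The first lemma is a version of the concatenation argument of \cite{KKL}.

\begin{lemma}\label{lem:concatenation}
Let $r\geq1$ and let $\ell\geq2$ be a power of $2$. Let $\bmu_a=(\mu_{1,a},\dots,\mu_{r,a})$ depend on a random element $a$ of a finite set. Suppose that, for independent copies $a_1,\dots,a_\ell$ of $a$ and every $j$,
$$
|G|\cdot\EE\max_{x\in G}\,(\mu_{j,a_1}*\dots*\mu_{j,a_\ell})(x)\leq K.
$$
Then there are $d\geq2$ and $C$, depending only on $r$ and $\ell$, such that every $1$-bounded $f$ satisfies
$$
\|f\|_{U^d}^{2^d}\geq\big(\EE_a[f]_{\bmu_a}/2K\big)^C.
$$
\end{lemma}

\begin{proof}
Write $\bmu_a=(\bnu_a,\lambda_a)$ with $\lambda_a=\mu_{r,a}$, and let $\delta=\EE_a[f]_{\bmu_a}>0$. The product defining $[f]_{\bmu_a}$ has a factor $f(x)$ or $\overline{f(x)}$ depending on $x$ alone. We remove it by Cauchy--Schwarz in $x$, which duplicates all other variables. Fix $a,a'$ and the shifts $h\sim\tilde\lambda_a$, $h'\sim\tilde\lambda_{a'}$. The remaining average has the shape of \eqref{eq:GCS} for the tuple $(\bnu_a,\bnu_{a'})$, with $f_0(x)=f(x+h)\overline{f(x+h')}$ up to conjugation. Hence
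$$
\EE_{a,a'}[f]_{(\bnu_a,\bnu_{a'},\lambda_a*\lambda_{a'})}\geq\delta^C.
$$
When $r=1$, this follows directly without \eqref{eq:GCS}. Repeating the step $\log_2\ell$ times gives
$$
\EE[f]_{(\bnu_{a_1},\dots,\bnu_{a_\ell},\lambda)}\geq\eta,\qquad\text{where }\lambda=\lambda_{a_1}*\dots*\lambda_{a_\ell}\text{ and }\eta=\delta^C.
$$
Outside an event of probability at most $\eta/2$, the measure $\tilde\lambda$ is at most $2K/\eta$ times the uniform measure. Therefore
$$
\EE_{h\in G}\EE_{a_1,\dots,a_\ell}\big|[\Delta_hf]_{(\bnu_{a_1},\dots,\bnu_{a_\ell})}\big|\geq\eta^2/4K.
$$
If $r=1$, the left side is $\EE_h|\EE_x\Delta_hf(x)|\leq\|f\|_{U^2}^2$, and we are done. If $r>1$, we use induction on $r$. The blocks $\bnu_{a_1},\dots,\bnu_{a_\ell}$ are independent. We fix the shifts outside one block, apply the induction hypothesis to the corresponding derivative of $f$, and average by Jensen's inequality. This replaces that block by uniform measures. Treating the blocks in turn proves the lemma.
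\end{proof}

Now let $\omega$ be a random element of a finite set, and let $Y_1,\dots,Y_s$ be $G$-valued functions of $\omega$. Let $\mathcal W$ be a set of $1$-bounded functions of $\omega$ which is closed under $w\mapsto|w|^2$. For $w\in\mathcal W$, put
$$
\Lambda_w(f_1,\dots,f_s)=\EE_{x,\omega}\,w(\omega)\prod_{j=1}^sf_j(x+Y_j).
$$
The second lemma is the degree lowering argument of \cite{Pel,PP}, in an abstract form similar to that of \cite{Fra}.

\begin{lemma}\label{lem:lowering}
Let $d\geq2$, $C_0\geq1$ and $\delta_0>0$. For each $\delta\in[\delta_0,1/2]$, let $\fM_\delta$ be a set of at most $\delta^{-C_0}$ characters. Suppose that the following hold for all such $\delta$ and all $w\in\mathcal W$.
\begin{enumerate}
\item[(a)] If the $f_j$ are $1$-bounded and $|\Lambda_w(f_1,\dots,f_s)|\geq\delta$, then $\|f_j\|_{U^d}\geq\delta^{C_0}$ for every $j$.
\item[(b)] If the $\chi_j$ are characters and $|\EE_\omega w\prod_j\chi_j(Y_j)|\geq\delta$, then $\chi_j\in\fM_\delta$ for every $j$.
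\end{enumerate}
Then there is $C=C(s,d,C_0)$ with the following property. If the $f_j$ are $1$-bounded, $\delta_0^{1/C}\leq\delta\leq1/2$ and $|\Lambda_w(f_1,\dots,f_s)|\geq\delta$, then $|\hat f_1(\chi)|\geq\delta^C$ for some $\chi\in\fM_{\delta^C}$.
\end{lemma}

\begin{proof}
We prove the following statement by induction on $m$, for all $w\in\mathcal W$. We invoke (a) and (b) only at bounded powers of $\delta$, so they remain applicable throughout.
\begin{quote}
$(*_m)$ If $f_{m+1},\dots,f_s$ are characters and $|\Lambda_w(f_1,\dots,f_s)|\geq\delta$, then $|\Lambda_w|\geq\delta^C$ after $f_m$ is replaced by a suitable character.
\end{quote}
For characters with $\chi_1\cdots\chi_s=1$, we have
\begin{equation}\label{eq:last}
\Lambda_w(f_1,\chi_2,\dots,\chi_s)=\hat f_1(\chi_1)\,\EE_\omega w\prod_{j=1}^s\chi_j(Y_j).
\end{equation}
This gives $(*_1)$. The lemma will follow from $(*_s),\dots,(*_2)$, \eqref{eq:last} and (b).

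Let $m\geq2$. Put $F_\omega(x)=w(\omega)\prod_{j\neq m}f_j(x+Y_j-Y_m)$ and $D=\EE_\omega F_\omega$, so that $\Lambda_w=\EE_xf_m(x)D(x)$. Replacing $f_m$ by $\bar D$ turns $\Lambda_w$ into $\EE|D|^2\geq\delta^2$. By (a), $\|D\|_{U^d}\geq\delta^C$. We claim that for $r\geq1$,
\begin{equation}\label{eq:lower}
\|D\|_{U^{r+2}}\geq\delta^C\quad\Longrightarrow\quad\|D\|_{U^{r+1}}\geq\delta^{C'}.
\end{equation}
Granting this, we reach $\|D\|_{U^2}\geq\delta^C$. Then $D$ has a Fourier coefficient of modulus at least $\delta^C$, which is $(*_m)$.

Assume the left side of \eqref{eq:lower}. There are a set $\mathcal H\subset G^r$ of density at least $\delta^C$ and characters $\chi_h$ with
\begin{equation}\label{eq:chi}
|\EE_x\Delta_hD(x)\chi_h(x)|\geq\delta^C\qquad(h\in\mathcal H).
\end{equation}
Set $\chi_h=1$ for $h\notin\mathcal H$. We average \eqref{eq:chi} over $h$, replace the absolute values by phases, and expand the factor $D(x+\sum h_j)$ as an average over $\omega$. Every other factor of $\Delta_hD(x)$ is independent of some $h_j$. So \eqref{eq:box}, followed by a shift in $x$, gives
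$$
\EE_{h,h'}\prod_\varepsilon1_{\mathcal H}(h^\varepsilon)\cdot\big|\EE_{x,\omega}\Delta_{h-h'}F_\omega(x)\,\chi_{h,h'}(x)\big|\geq\delta^C,\qquad\chi_{h,h'}=\prod_\varepsilon\cC^{|\varepsilon|}\chi_{h^\varepsilon}.
$$
A derivative of a character is a constant. Hence the absolute value above equals
$$
\big|\Lambda_{|w|^{2^r}}(\Delta_{h-h'}f_1,\dots,\Delta_{h-h'}f_{m-1},\chi_{h,h'},1,\dots,1)\big|.
$$
Whenever this is at least $\delta^C$, the statements $(*_{m-1}),\dots,(*_1)$ and (b) place $\chi_{h,h'}$ in a fixed set of at most $\delta^{-C}$ characters. By the pigeonhole principle, we can fix $h'$ and $\chi$ so that $\chi_{h,h'}=\chi$ for at least $\delta^C|G|^r$ elements $h\in\mathcal H$. For these elements, $\chi_h=\prod_{j=1}^r\psi_{j,h}$, where $\psi_{j,h}$ is a character defined for all $h\in G^r$ and independent of $h_j$. We square \eqref{eq:chi} and extend the average to all $h$ by positivity. This gives
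$$
\EE_{x,k\in G}\EE_{h\in G^r}\Delta_h(\Delta_kD)(x)\prod_{j=1}^r\psi_{j,h}(k)\geq\delta^C.
$$
By \eqref{eq:box} with $F(h)=\Delta_kD(x+\sum h_j)$, the left side is at most $\|D\|_{U^{r+1}}^2$. This proves \eqref{eq:lower}.
\end{proof}

\section{Proofs of Theorems \ref{th:multilinear} and \ref{th:minor}}\label{sec:minor}
We fix a smooth even function $\psi:\RR^2\to[0,1]$ which is supported in $(-1/2,1/2)^2$ and equals $1$ on $[-1/4,1/4]^2$. For a real number or vector, $\|\cdot\|$ denotes the distance to the integer lattice in the supremum norm.

\subsection{A proof of Theorem \ref{th:multilinear}}
In this subsection constants may depend on $t$. We may assume that $Q$, and hence $P_0=\min_lP_l$, is large. Put $M=2^{t+5}UP$ and $G=\ZZ[i]/M\ZZ[i]$. We apply Lemma \ref{lem:lowering} with $\omega=(u,a)$, $Y_j=uv_j(a)$ and $\delta_0=P_0^{-c}$. We take $\mathcal W$ to be the set of all $1$-bounded functions of $a$.

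\smallskip
\emph{Hypothesis} (a). Suppose that $|\Lambda_w(f_1,\dots,f_s)|\geq\delta$, and fix $j$. Let $U'=\lfloor\delta U/100s\rfloor$, and let $h_k$ for $k\neq j$ be independent and uniform in $\BB(U')$. Replace $u$ by $u+\sum h_k$ and $x$ by $x-\sum v_kh_k$. This changes $\Lambda_w$ by at most $\delta/2$, and the argument of $f_k$ does not involve $h_k$. By \eqref{eq:box},
$$
\EE_a[f_j]_{(\mu_{k,a})_{k\neq j}}\geq\delta^C,
$$
where $\mu_{k,a}$ is the law of $(v_j(a)-v_k(a))h_k$ in $G$. Each $v_j-v_k$ is a non-zero polynomial in the real coordinates of $a$, so it vanishes with probability $O(1/P_0)$. We may therefore condition on none of them vanishing. It remains to check the hypothesis of Lemma \ref{lem:concatenation} with $K\ll\delta^{-2}$.

Let $\beta=v_j(a)-v_k(a)$. We claim that for $0\neq g\in\ZZ[i]$ and $\eta>0$,
\begin{equation}\label{eq:beta}
\PP(\beta\neq0,\ g\mid\beta)\ll|g|^{-c},\qquad\PP(0<|\beta|\leq\eta P)\ll\eta^c.
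\end{equation}
Write $v_j=b_1\cdots b_t$, and let $J$ be the set of places where $v_k$ differs from $v_j$. Then $\beta=2i\im(b)\prod_{l\notin J}b_l$ with $b=\prod_{l\in J}b_l$. Estimates of the form \eqref{eq:beta}, with $P$ replaced by the natural size of each factor, pass from factors to products. For the first estimate this uses the divisor bound for $g$. Both estimates clearly hold for a single $b_l$, so it suffices to treat $\im b$.

Write $b=b_lb'$, where $P_l$ is largest among $l\in J$, and put $P_J=\prod_{m\in J}P_m\leq P_l^t$. If $g\mid\im b\neq0$, then $\im b$ is divisible by the least positive integer $n$ in $g\ZZ[i]$, and $|g|\leq n\ll P_l^t$. The probability that $b'$ is non-zero and divisible by a rational divisor of $n$ exceeding $\sqrt n$ is $O(n^{-c})$. For any other non-zero $b'$, the condition $n\mid\im b$ confines $b_l$ to a lattice of index at least $\sqrt n$. This has probability $O(n^{-1/2}+P_l^{-1})=O(n^{-c})$. Similarly, if $0<|\im b|\leq\eta P_J$, then $\eta\geq P_l^{-t}$. Either $0<|b'|\leq\sqrt\eta\,P_J/P_l$, or $b_l$ lies within $\sqrt\eta\,P_l$ of a line determined by $b'$. These events have probability $O(\eta^c+P_l^{-1})=O(\eta^c)$. This proves \eqref{eq:beta}.

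Let $\beta_1,\dots,\beta_\ell$ be independent copies of the conditioned variable $\beta$, and let $g$ be their greatest common divisor. Order them so that $|\beta_1|$ is largest. If $\ell$ is a large enough power of $2$, then \eqref{eq:beta} gives
\begin{equation}\label{eq:moments}
\EE|g|^4\ll1,\qquad\EE(P/|\beta_1|)^4\ll1.
\end{equation}
Fix the $\beta_m$, and let $h_1,\dots,h_\ell$ be independent and uniform in $\BB(U')$. The sum $\sum\beta_mh_m$ is $O(M)$, so its class in $G$ determines it up to $O(1)$ possibilities. Since $U'\geq|\beta_1|^2$, the law of each $h_m$ modulo $\beta_1$ is at most $4$ times the uniform law. Thus $\sum_{m\geq2}\beta_mh_m$ lies in a given class modulo $\beta_1$ with probability $O(|g|^2/|\beta_1|^2)$. The value of the full sum then determines $h_1$. Hence
$$
|G|\max_{x\in G}\PP\Big(\sum_m\beta_mh_m=x\Big)\ll\frac{M^2|g|^2}{U'^2|\beta_1|^2}\ll\delta^{-2}|g|^2\frac{P^2}{|\beta_1|^2}.
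$$
By \eqref{eq:moments}, this has expectation $O(\delta^{-2})$. Lemma \ref{lem:concatenation} now gives (a).

\smallskip
\emph{Hypothesis} (b). Write $\chi_j(z)=e(\xi_j\cdot z)$ with $\xi_j\in M^{-1}\ZZ^2$. The phase $\sum_j\xi_j\cdot(uv_j(a))$ is real-linear in each of $u,a_1,\dots,a_t$. Its $2^{t+1}$ coefficients are fixed integral linear forms in the $2s$ coordinates of the $\xi_j$. These forms have rank $2s$, because $uv_j$ and $\overline{uv_j}$ are $2s$ distinct monomials in $u,\bar u,a_l,\bar a_l$.

Suppose that $|\EE w\prod\chi_j(Y_j)|\geq\delta$. Let $\theta$ be the coefficient of $n_0n_1\cdots n_t$, where $n_0$ is a real coordinate of $u$ and $n_l$ is one of $a_l$. The weight $w$ and each of the other monomials omit at least one of $n_0,\dots,n_t$. By \eqref{eq:box},
$$
\EE\,e\Big(\theta\prod_{l=0}^t(n_l-n_l')\Big)\geq\delta^C.
$$
Summing over $n_0$ and $n_0'$, we find $\|\theta k_1\cdots k_t\|\leq\delta^{-C}/U$ for a proportion at least $\delta^C$ of the tuples with $1\leq k_l\leq2P_l$.

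We recall Vinogradov's lemma \cite[Lemma 3.2]{GT}. If $\|k\alpha\|\leq\eta$ for at least $\gamma Y$ integers $k\in[1,Y]$, where $\gamma<1/2$, $\eta\leq\gamma/4$ and $Y\geq2/\gamma$, then $\|n\alpha\|\ll\eta\gamma^{-C}/Y$ for some $1\leq n\ll\gamma^{-C}$. We apply it to $k_1,\dots,k_t$ in turn, fixing the resulting $n$ each time by the pigeonhole principle. This gives $\|n\theta\|\leq\delta^{-C}/M$ for some $1\leq n\leq\delta^{-C}$. By the rank condition, every $\xi_j$ lies in $\fM(\delta^{-C})$, where
$$
\fM(Y)=\{\xi\in M^{-1}\ZZ^2/\ZZ^2:\|n\xi\|\leq Y/M\text{ for some }1\leq n\leq Y\}.
$$
Since $|\fM(Y)|\ll Y^3$, this proves (b).

\smallskip
\emph{Transference to $X$.} We choose $w(a)$ to be a phase. Lemma \ref{lem:lowering} then shows that all $1$-bounded functions $g_j$ on $G$ satisfy
\begin{equation}\label{eq:finite}
\EE_a\Big|\EE_{z,u}\prod_jg_j(z+uv_j(a))\Big|\ll Q^{-c_0}+\max_{\xi\in\fM(Q)}|\hat g_1(\xi)|^{c_0}
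\end{equation}
for some $0<c_0<1$. Put $K=Q^{c_0/2s}$, and choose $p$, depending only on $t$, with $K^{1-p/s}\leq1/Q$. Let $f_j'=f_j1_{|f_j|\leq K}$. Then $\|f_j-f_j'\|_s\leq1/Q$. By H\"older's inequality, replacing each $f_j$ by $f_j'$ changes the left side of \eqref{eq:multilinear} by $O(1/Q)$.

For $x\in X$ and $z\in[-M/2,M/2)^2$, put
$$
g_{2,x}(z)=K^{-1}1_{\BB(M/8)}(z)f_2'(T^zx),\qquad g_{j,x}(z)=K^{-1}\psi(z/M)f_j'(T^zx)\quad(j\neq2).
$$
We have $|uv_j(a)|\leq M/16$. So if $z+uv_2(a)\in\BB(M/8)$, all the points $z+uv_j(a)$ lie in $\BB(M/4)$. Integrating \eqref{eq:finite} over $x$, we see that the left side of \eqref{eq:multilinear} is
$$
\ll Q^{-1}+K^s\Big(Q^{-1}+\int_X\max_{\xi\in\fM(Q)}|\hat g_{1,x}(\xi)|\,d\mu\Big)^{c_0}.
$$
In the integral we may change $f_1'$ back to $f_1$ at a cost $O(1/Q)$. Each $\xi\in\fM(Q)$ is at distance at least $Q^2/M$ from the support of $\nu_{f_1}$. By Poisson summation and the spectral theorem,
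$$
\Big\|M^{-2}\sum_z\psi(z/M)e(-\xi\cdot z)\,f_1\circ T^z\Big\|_2\ll Q^{-4}.
$$
Hence the integral is $O(1/Q)$, and \eqref{eq:multilinear} follows.\qed

\subsection{A proof of Theorem \ref{th:minor}}
We write the points of $\ZZ^4$ as $(w,z)$ with $w,z\in\ZZ[i]$. By symmetry, we may assume that $f$ is minor for the action of the variable $z$. Let $r(m)$ be the number of $z\in\ZZ[i]$ with $|z|^2=m$.

\smallskip
\emph{The orbits.} Let $\cP$ be the set of primes $p\equiv1\pmod4$ with $L^{1/4}<\log p\leq L^{3/4}$. Then
\begin{equation}\label{eq:mertens}
\sum_{p\in\cP}\frac1p=\frac14\log L+O(1).
\end{equation}
Fix factorizations $p=\pi_p\bar\pi_p$, and put $\kappa=\lfloor\log L\rfloor$. Let $\mathcal D$ be the set of products of at most $\kappa$ distinct primes from $\cP$. Every $n\in\mathcal D$ is $R^{o(1)}$. Let $V(n)$ be the set of all products obtained by choosing one of $\pi_p,\bar\pi_p$ for each $p\mid n$.

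For $z\neq0$, consider the primes $p\in\cP$ with $p\,\|\,|z|^2$. Let $n(z)$ be the product of the $\kappa$ smallest of them, or of all of them if there are fewer. Put $n(0)=1$ and $\omega(z)=|V(n(z))|$. By unique factorization, $z=uv$ for a unique $v\in V(n(z))$ and $u\in\ZZ[i]$. We call $uV(n(z))$ the \emph{orbit} of $z$. It has $\omega(z)$ elements, and the orbits partition every circle $|z|^2=m$. Define
$$
Z(x,z)=\omega(z)^{-1/2}\Big|\sum_{v\in V(n(z))}f\big(T^{(0,uv)}x\big)\Big|.
$$
Grouping the points of $S_N$ into orbits gives
\begin{equation}\label{eq:orbits}
|A_Nf(x)|\leq\frac1{|S_N|}\sum_{(w,z)\in S_N}\omega(z)^{-1/2}Z\big(T^{(w,0)}x,z\big).
\end{equation}

We first show that on every sphere most points have a large orbit. Let $F_1,F_2$ be non-negative multiplicative functions bounded by the divisor function. Henriot's uniform Nair--Tenenbaum bound \cite[Corollary 2]{Hen} gives
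$$
\sum_{0<m<N}F_1(m)F_2(N-m)\ll N(\log\log N)^C\prod_{2<p\leq N}\Big(1+\frac{F_1(p)+F_2(p)-2}p\Big).
$$
Here one applies that corollary to the polynomials $m$ and $m-N$ on dyadic intervals in $[N^{1/2},N/2]$, and uses the symmetry $m\mapsto N-m$. We take $F_2=r/4$ and $F_1(m)=2^{-j(m)/2}r(m)/4$, where $j(m)$ counts the $p\in\cP$ with $p\,\|\,m$. By \eqref{eq:mertens}, the product is $O(L^{-(2-\sqrt2)/4})$. Now $\omega(z)^{-1/2}\leq2^{-\kappa/2}+2^{-j(|z|^2)/2}$ for $z\neq0$, and the terms $m=0,N$ are negligible. Since $(2-\sqrt2)/4>1/7$, we obtain
\begin{equation}\label{eq:large}
\frac1{|S_N|}\sum_{(w,z)\in S_N}\omega(z)^{-1/2}\ll L^{-1/7}\qquad(N\in\cN_R).
\end{equation}

\smallskip
\emph{A high moment.} Let $k=128$. We claim that if $p_0$ and $C_1$ are large enough, then
\begin{equation}\label{eq:high}
\sum_{|z|\leq R}\int_XZ(x,z)^{2k}\,d\mu\ll R^2L.
\end{equation}
Let $U_n$ be the power of $2$ in $[R/\sqrt n,2R/\sqrt n)$. By positivity, the left side of \eqref{eq:high} is at most
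$$
\sum_{n\in\mathcal D}|V(n)|^{1-k}\sum_{v_1,\dots,v_{2k}\in V(n)}\ \sum_{u\in\BB(U_n)}\int_X\prod_{j=1}^{2k}f\big(T^{(0,uv_j)}x\big)\,d\mu.
$$
There are $O(|V(n)|^k)$ tuples in which every entry is repeated. They contribute
$$
\ll R^2\sum_{n\in\mathcal D}\frac{|V(n)|}n\leq R^2\prod_{p\in\cP}\Big(1+\frac2p\Big)\ll R^2L.
$$

For the other tuples we take the absolute value of the sum over $u$, and discard the factor $|V(n)|^{1-k}$. By symmetry, we may assume that $v_1$ differs from all other entries. For $I\subset\{2,\dots,2k\}$, let $a_I$ be the product of those factors $\pi_p$ or $\bar\pi_p$ of $v_1$ which are conjugated in $v_j$ exactly when $j\in I$. Then
$$
v_j=\prod_{I\not\ni j}a_I\prod_{I\ni j}\bar a_I,\qquad n=\prod_I|a_I|^2.
$$
So the $a_I$ determine $n$ and the tuple. Each $a_I$ is either $1$ or has modulus at least $\exp(L^{1/4}/2)$.

We classify the tuples by the set of $I$ with $a_I\neq1$, by the powers $P_I$ of $2$ with $P_I/2<|a_I|\leq P_I$, and by $U=U_n$. There are $O(L^{4^k})$ classes. Within a class, the $v_j$ are fixed conjugate monomials in the variables $a_I\neq1$, and the monomial $v_1$ differs from the others. We collect equal monomials, so that $f_1=f$ and the other $f_j$ are powers of $f$. The product $P$ of the $P_I$ satisfies $R\leq UP\ll R$ and $P=R^{o(1)}$. Thus Theorem \ref{th:multilinear} applies with $Q=L^{C_1}$, provided that $p_0\geq2kp$ for each of the finitely many exponents $p$ involved. After extending the sum over the $a_I$ to the full boxes, each class contributes $O(R^2L^{-cC_1})$. Taking $C_1$ large proves \eqref{eq:high}.

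\smallskip
\emph{The exceptional orbits.} Put $\tau=L^{1/14}$. For $0\leq m\leq R^2$, define
$$
b(x,m)=\sum_{|z|^2=m}Z(x,z)1_{Z(x,z)>\tau},
$$
and let $b(x,m)=0$ for all other $m$. We use Cauchy--Schwarz twice, the bound $\sum_{m\leq R^2}r(m)^3\ll R^2L^3$, and \eqref{eq:high}. This gives
\begin{equation}\label{eq:b}
\sum_m\|b(\cdot,m)\|_2^2\leq\Big(\sum_{m\leq R^2}r(m)^3\Big)^{1/2}\Big(\sum_{|z|\leq R}\int_XZ^41_{Z>\tau}\,d\mu\Big)^{1/2}\ll R^2L^2\tau^{2-k}=R^2L^{-7}.
\end{equation}
By \eqref{eq:orbits} and \eqref{eq:large}, we have $|A_Nf|\leq CL^{-1/14}+H$ for all $N\in\cN_R$, where
$$
H(x)=R^{-2}\sup_N\sum_{w\in\BB(R)}b\big(T^{(w,0)}x,N-|w|^2\big).
$$

It remains to bound $H$. Put $b_\alpha=\sum_mb(\cdot,m)e(m\alpha)$ and $W(\alpha)=\sup_\xi\big|\sum_{|n|\leq R}e(\alpha n^2+\xi n)\big|$. Fourier inversion in $N$ gives
$$
H(x)\leq R^{-2}\int_0^1\Big|\sum_{w\in\BB(R)}e(\alpha|w|^2)\,b_\alpha\big(T^{(w,0)}x\big)\Big|\,d\alpha.
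$$
By the spectral theorem, the inner sum has $L^2$ norm at most $W(\alpha)^2\|b_\alpha\|_2$. Every $\alpha$ has a reduced approximation $a/q$ with $q\leq R$ and $|q\alpha-a|\leq1/R$. The classical estimate for quadratic Weyl sums then reads $W(\alpha)\ll RL(q+R^2|q\alpha-a|)^{-1/2}$. Hence $\int_0^1W^4\,d\alpha\ll R^2L^5$. By Cauchy--Schwarz, Parseval's identity and \eqref{eq:b},
$$
\|H\|_2^2\ll R^{-4}\cdot R^2L^5\cdot R^2L^{-7}=L^{-2}.
$$
This proves the theorem.\qed

\section{A proof of Theorem \ref{th:main} and applications}\label{sec:main}

\subsection{A proof of Theorem \ref{th:main}}
Let $\|f\|_{p_0}\leq1$. A bounded Borel function on $\TT^4$ acts on $L^2(X)$ by the spectral theorem, and we call it the multiplier of the resulting operator. The multiplier of $A_N$ is $m_N(\xi)=|S_N|^{-1}\sum_{y\in S_N}e(y\cdot\xi)$. Below, $R$ is always determined by $N\in\cN_R$.

\smallskip
\emph{Removing the minor arcs.} We use the theorem of Ionescu and Wainger \cite[Theorem 1.5]{IW} in the following form. For $\delta>0$ and every large integer $Q$, there is a set of integers $Y$ with $\{1,\dots,Q\}\subset Y\subset[1,\exp(Q^\delta)]$ and the following property. For $0<\eta\leq\exp(-Q^{2\delta})$ and $1<p<\infty$, the multiplier
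$$
\sum_{\theta\in\QQ^2,\ \ord(\theta)\in Y}\psi\big((\xi-\theta)/\eta\big)
$$
has norm $O_{p,\delta}((\log Q)^{2/\delta})$ on $\ell^p(\ZZ^2)$. By Calder\'on's transference principle \cite{Cal}, the same bound holds on $L^p(X)$.

Take $Q=\lfloor L^{C_1}\rfloor$, $\delta=1/(4C_1)$ and $\eta=\rho$. The elements of $Y=Y_R$ are at most $\exp(L^{1/4})$. Let $\Pi'$ and $\Pi''$ be the resulting operators in the first two and the last two coordinates, and put $\Pi_R=\Pi'\Pi''$. These operators preserve real functions, and
$$
f-\Pi_Rf=(1-\Pi'')f+(1-\Pi')\Pi''f.
$$
Both terms have $L^{p_0}$ norm $O((\log L)^C)$. After normalization, Theorem \ref{th:minor} applies to their real and imaginary parts. The sum of $(\log L)^CL^{-2}$ over the powers $R$ of $2$ converges. Therefore
\begin{equation}\label{eq:step1}
\sup_{N\in\cN_R}|A_N(f-\Pi_Rf)|\to0\quad\text{almost everywhere as }R\to\infty.
\end{equation}

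\smallskip
\emph{The main term.} Let $\Phi=\psi\otimes\psi$. For a pair $\bq=(q',q'')$ of positive integers, let $q$ denote their least common multiple. Let $\Theta_{\bq}$ be the set of $(\theta',\theta'')\in\TT^2\times\TT^2$ with $\ord(\theta')=q'$ and $\ord(\theta'')=q''$. Its elements have order $q$. The multiplier of $\Pi_R$ is the sum of $\Phi((\xi-\theta)/\rho)$ over $\theta\in\Theta_{\bq}$ and $\bq\in Y_R^2$. There are $R^{o(1)}$ terms, and their supports are disjoint.

For rational $\alpha$ and $\theta$, let $G(\alpha,\theta)$ be the mean value of $e(\alpha|y|^2+\theta\cdot y)$ over $y\in\ZZ^4$. Put
$$
K(n,\ell,N)=\sum_{a\in(\ZZ/n\ZZ)^\times}e(-aN/n)\,G(a/n,\ell/n).
$$
The Gauss sums in this formula satisfy $|G(a/n,\ell/n)|\leq4n^{-2}$. Let $\sigma$ be the invariant probability measure on the unit sphere of $\RR^4$. Both $\hat\sigma(\zeta)$ and its gradient are $O((1+|\zeta|)^{-3/2})$. Magyar \cite[Lemma 1]{Mag07} (see also \cite[Section 2]{Hug19}) proved that, uniformly in $\xi$,
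$$
|S_N|\,m_N(\xi)=\pi^2N\sum_{n\leq\sqrt N}\sum_{\ell\in\ZZ^4}K(n,\ell,N)\Psi(n\xi-\ell)\,\hat\sigma\big(\sqrt N(\xi-\ell/n)\big)+O(N^{3/4+\epsilon}).
$$
Here $\Psi$ is smooth, supported in $[-1/4,1/4]^4$ and equal to $1$ on $[-1/8,1/8]^4$. Moreover, if $n=2^jn'$ with $n'$ odd, then Weil's bound \cite[(1.13)]{Mag07} gives $K(n,\ell,N)\ll n^{-3/2+\epsilon}2^{j/2}\gcd(n',N)^{1/2}$.

Suppose that $\xi$ is within $\rho$ of $\theta\in\Theta_{\bq}$, where $\bq\in Y_R^2$. For each $n$, at most one $\ell$ contributes. By Weil's bound, the terms with $n>R^{1/10}$ contribute $O(R^{-1/25})$ to $m_N(\xi)$. If $n\leq R^{1/10}$ and $\ell/n\neq\theta$, then $|\xi-\ell/n|\gg R^{-1/9}$, and these terms contribute $O(R^{-1})$. Thus
\begin{equation}\label{eq:local}
m_N(\xi)=c_N(\theta)\,\hat\sigma\big(\sqrt N(\xi-\theta)\big)+O(R^{-1/25}),\qquad c_N(\theta)=\frac{\pi^2N}{|S_N|}\sum_{n\leq R^{1/10},\ q\mid n}K(n,n\theta,N).
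\end{equation}

Let $\mathcal A_q$ be the set of $\alpha\in\QQ/\ZZ$ whose order is a multiple of $q$ with the same prime factors as $q$. Each reduced fraction $a/n$ with $q\mid n$ is uniquely a sum $\alpha+\alpha'$, where $\alpha\in\mathcal A_q$ and $\ord(\alpha')$ is prime to $q$. By the Chinese remainder theorem, $G(a/n,\theta)=G(\alpha,\theta)G(\alpha',0)$. Hence
\begin{equation}\label{eq:c}
c_N(\theta)=\sum_{\alpha\in\mathcal A_q}\gamma_N(q,\alpha)G(\alpha,\theta),\qquad|\gamma_N(q,\alpha)|\leq\frac{\pi^2N}{|S_N|}\sum_{n\geq1}|K(n,0,N)|\ll1.
\end{equation}
For the last bound, note that $K(n,0,N)$ is multiplicative in $n$ and has modulus at most $4/n$. For an odd prime $p$, the number $p^2K(p,0,N)$ is a Ramanujan sum. So the series is $O(\prod_{p\mid N}(1+1/p))$, which is $O(|S_N|/N)$ by Jacobi's formula. We also have
\begin{equation}\label{eq:phi}
\sum_{\alpha\in\mathcal A_q}\ord(\alpha)^{-2}\leq\frac1q\prod_{p\mid q}\Big(1-\frac1p\Big)^{-1}=\frac1{\varphi(q)}.
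\end{equation}
In particular, $c_N(\theta)=O(1)$.

Let $M_N$ be the operator with multiplier
$$
\sum_{\bq\in Y_R^2}\sum_{\theta\in\Theta_{\bq}}c_N(\theta)\,\hat\sigma\big(\sqrt N(\xi-\theta)\big)\,\Phi\big((\xi-\theta)/\rho\big).
$$
Write $(A_N\Pi_R-M_N)f=\sum_yk_N(y)f\circ T^y$. By \eqref{eq:local} and Parseval's identity, $\|k_N\|_{\ell^2}\leq\rho^2R^{-1/25+o(1)}$. The kernel $k_N$ is a sum of $R^{o(1)}$ terms. Each is the convolution of a measure of mass $O(1)$ supported in $|y|\leq R$ with a modulation of the Schwartz function $\rho^4\hat\Phi(\rho y)$. Since $\rho R=R^{1/100}$, the sum of $|k_N|$ over $|y|>2R$ is $O(R^{-1})$. Cauchy--Schwarz on $|y|\leq2R$ now gives $\|k_N\|_{\ell^1}\leq R^{-1/50+o(1)}$. As $p_0\geq400$,
$$
\Big\|\sup_{N\in\cN_R}|(A_N\Pi_R-M_N)f|\Big\|_{p_0}\leq R^{2/p_0-1/50+o(1)}\ll R^{-1/100}.
$$
Together with \eqref{eq:step1}, this shows that $A_Nf-M_Nf\to0$ almost everywhere along $\cN$.

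\smallskip
\emph{A fixed denominator.} Fix $q$, and consider those large $R$ for which $\rho\leq1/(100q^2)$. Write $\zeta$ for $\xi$ minus a nearest point of $q^{-1}\ZZ^4$. For $R^2/4<N\leq R^2$, let $W_{q,N}$ be the operator with multiplier $w_N=\hat\sigma(\sqrt N\zeta)\Phi(\zeta/\rho)$. Let $E_q$ be the orthogonal projection onto the $q\ZZ^4$-invariant functions. We claim that for $g\in L^2(X)$,
\begin{equation}\label{eq:W}
\Big\|\sup_N|W_{q,N}g|\Big\|_2\ll\|g\|_2,\qquad W_{q,N}g\to E_qg\quad\text{almost everywhere},
\end{equation}
where the implied constant is absolute.

Let $B_R$ be the average of $T^{qy}$ over $y\in\{1,\dots,\lfloor R/q\rfloor\}^4$, and let $b_R$ be its multiplier. The bounds for $\hat\sigma$ and for geometric sums give
$$
|w_{R^2}-b_R|+R^2|w_{N+1}-w_N|\ll\min\big(R|\zeta|,(R|\zeta|)^{-1/2}\big)\qquad(R^2/4<N<R^2).
$$
Telescoping in $N$, we obtain
$$
\sum_R\Big\|\sup_{R^2/4<N\leq R^2}|W_{q,N}g-B_Rg|\Big\|_2^2\ll\int\sum_R\min\big(R^2|\zeta|^2,(R|\zeta|)^{-1}\big)\,d\nu_g\ll\|g\|_2^2.
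$$
So \eqref{eq:W} follows from Wiener's maximal and pointwise ergodic theorems for the averages $B_R$.

\smallskip
\emph{The sum over denominators.} Let $\mathfrak N_{\bq}$ be the union of the cubes $\|\xi-\theta\|\leq1/(100q^2)$ for $\theta\in\Theta_{\bq}$. For $\alpha\in\mathcal A_q$, consider the multiplier which equals $G(\alpha,\theta)$ on the cube about $\theta$ and vanishes outside $\mathfrak N_{\bq}$. Let $f_{\bq,\alpha}$ be the result of applying it to $f$. By \eqref{eq:c},
$$
M_Nf=\sum_{\bq\in Y_R^2}\sum_{\alpha\in\mathcal A_q}\gamma_N(q,\alpha)\,W_{q,N}f_{\bq,\alpha}.
$$
There are $O(D^{1+\epsilon})$ pairs $\bq$ with $D\leq q<2D$, and the corresponding sets $\mathfrak N_{\bq}$ are disjoint. By \eqref{eq:phi} and Cauchy--Schwarz,
$$
\sum_{\bq:\,D\leq q<2D}\ \sum_{\alpha\in\mathcal A_q}\|f_{\bq,\alpha}\|_2\leq\sum_{\bq:\,D\leq q<2D}\frac{4\,\nu_f(\mathfrak N_{\bq})^{1/2}}{\varphi(q)}\ll D^{-1/3}.
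$$
Hence $\sum_{\bq,\alpha}\sup_N|W_{q,N}f_{\bq,\alpha}|$ is finite almost everywhere, by \eqref{eq:W}. Dominated convergence for series gives
$$
\limsup_{N\in\cN}|M_Nf|\ll\sum_{\bq,\alpha}|E_qf_{\bq,\alpha}|\quad\text{almost everywhere}.
$$
The points of $\mathfrak N_{\bq}$ of order dividing $q$ are exactly those of $\Theta_{\bq}$. Therefore
$$
\Big\|\limsup_{N\in\cN}|A_Nf|\Big\|_2\ll\sum_{\bq}\frac{\nu_f(\Theta_{\bq})^{1/2}}{\varphi(q)}\leq\Big(\sum_{\bq}\frac{q^{1/2}}{\varphi(q)^2}\Big)^{1/2}\Big(\sum_{\bq}\frac{\nu_f(\Theta_{\bq})}{q^{1/2}}\Big)^{1/2}.
$$
The first series on the right converges. This proves \eqref{eq:main}.\qed

\subsection{A proof of Corollary \ref{cor:pinned}}
Let $X$ be the orbit closure of $1_E$ in $\{0,1\}^{\ZZ^4}$ under the shift $T$, and let $B=\{x\in X:x(0)=1\}$. By Furstenberg's correspondence principle, there is an invariant probability measure $\mu$ on $X$ with $\mu(B)=\delta$.

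Let $Q$ be a large integer and $D=Q!$. The projections $E_{D^j}$ increase with $j$. So there is $q=D^j$ with $0\leq j<Q$ such that $\|E_{qD}1_B-E_q1_B\|_2^2\leq1/Q$. We apply Theorem \ref{th:main} to the action $y\mapsto T^{qy}$ and the function $f=1_B-E_q1_B$. Let $A_N'$ denote the spherical averages of this action. The points of order at most $Q$ have total $\nu_f$-measure at most $\|E_{qD}f\|_2^2\leq1/Q$. Hence
$$
\int_X\limsup_{N\in\cN}|A_N'1_B-E_q1_B|^2\,d\mu\ll Q^{-1/2}.
$$

The part of $B$ on which $E_q1_B\leq\delta-\epsilon/2$ has measure at most $\delta-\epsilon/2$. The rest of $B$ thus has measure at least $\epsilon/2$. If $Q$ is large in terms of $\epsilon$, it contains a point $x_0$ at which the limit superior above is less than $\epsilon^2/4$. Then $A_N'1_B(x_0)>\delta-\epsilon$ for all $N\in\cN$ beyond some $N_0$. On any finite subset of $\ZZ^4$, the point $x_0$ agrees with a translate of $1_E$. Taking the ball of radius $q\sqrt{N_1}$ proves the corollary.\qed

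\subsection{A proof of Proposition \ref{prop:three}}
Here $d=3$, and $S_N$ is non-empty for all $N\equiv1\pmod4$. Let $\mathcal F$ be a finite set of primes $p\equiv3\pmod4$. Let $E$ be the set of $y\in\ZZ^3$ such that no $p\in\mathcal F$ divides $y_1$ exactly once. It has period $q=\prod_{p\in\mathcal F}p^2$ and density $\prod_{p\in\mathcal F}(1-p^{-1}+p^{-2})$, which can be made arbitrarily small.

Given $x\in\ZZ^3$ and $k\geq1$, choose $N\in[k,k+4q]$ with $N\equiv1\pmod4$ such that for each $p\in\mathcal F$,
$$
N\equiv x_1^2\pmod{p^2}\quad\text{if }p\nmid x_1,\qquad N\equiv p\pmod{p^2}\quad\text{if }p\mid x_1.
$$
We claim that $x+S_N\subset E$. Suppose that $y\in x+S_N$ and $p\,\|\,y_1$ for some $p\in\mathcal F$. Modulo $p^2$, the number $N-(y_1-x_1)^2$ is congruent to $y_1(2x_1-y_1)$ in the first case and to $p$ in the second. In both cases it is exactly divisible by $p$. This is impossible for a sum of two squares.

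Let $\epsilon>0$. For each $k$, take such a set $E$ of density less than $2^{-k}\epsilon$. By the Rokhlin lemma \cite{KW}, there is a tower of measure greater than $1-2^{-k}$, indexed by a cube whose side is a large multiple of $q$. Let $B_k$ be the union of the levels indexed by $E$. Then $\mu(B_k)<2^{-k}\epsilon$. At each point of a level at distance more than $\sqrt{k+4q}$ from the boundary of the cube, we have $A_N1_{B_k}=1$ for some $N\geq k$ with $N\equiv1\pmod4$. These levels have total measure greater than $1-2^{1-k}$ if the cube is large. The set $B=\bigcup_kB_k$ has measure less than $\epsilon$, and it has the required property by the Borel--Cantelli lemma.\qed

\end{document}
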